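\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sech}{\operatorname{sech}}

\title{The Topology of Translators with Paraboloidal Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

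\begin{document}

\begin{abstract}
We prove that every connected orientable surface with at least three ends, annular isolated ends, and at most two limit ends can be properly embedded in $\R^3$ as a translator of the mean curvature flow, with each isolated end asymptotic to a bowl soliton.
We stack copies of the bowl and balance the necks between them against a potential that vanishes to fourth order at the apex.
The analogues of the L\'opez--Ros theorem, of the Hoffman--Meeks conjecture, and of the Meeks--P\'erez--Ros classification therefore all fail in this class.
Applications include a translating version of Riemann's minimal surface, which answers a question of Chang and Ooi.
\end{abstract}

\maketitle

\section{Introduction}

A family of surfaces moves by mean curvature flow (MCF) when its normal velocity equals its mean curvature vector.
A translator is a surface whose evolution is a rigid slide in a fixed direction.
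Translators serve as models for singularities of the flow.
They are also minimal surfaces for a conformally flat metric, and much of their theory consists in finding out which classical theorems on minimal surfaces survive.

We write points of $\R^3$ as $(x,z)$, with $x\in\R^2$, and take the velocity to be $-\ee_3$.
A surface is then a translator when
\begin{equation}\label{eq:translator}
\cH:=\vec H+\ee_3^{\perp}=0,
\end{equation}
or equivalently when it is minimal for Ilmanen's metric $\bar g=e^{-z}g_{\rm eucl}$ \cite{Ilm}.

Several classes of translators are now completely understood.
Complete vertical graphs are classified in \cite{HIMW}.
Surfaces that become graphs after the removal of vertical lines are classified through the work of Hoffman--Mart\'in--White \cite{HMW1,HMW2}, Mart\'in--S\'aez--Tsiamis \cite{MST}, and Mart\'in--S\'aez--Tsiamis--White \cite{MSTW}.
Embedded translators in a slab with finite genus and entropy below three are classified by Gama--Mart\'in--M\o ller \cite{GMM}.
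Every example of finite entropy in these lists lies in a vertical slab, with one exception: the bowl soliton.

Ends asymptotic to the bowl, which we call \emph{paraboloidal}, play the role that planar and catenoidal ends play for minimal surfaces.
Few embedded translators with such ends are known.
With one end and finite genus there is only the bowl, by a theorem of Mart\'in--Savas-Halilaj--Smoczyk \cite{MSS}.
With two ends there are the translating catenoids of Clutterbuck--Schn\"urer--Schulze \cite{CSS}.
With three ends, D\'avila--del Pino--Nguyen \cite{DPN} constructed examples of large genus, and Smith \cite{Smi} examples of every positive genus, modelled on the Costa--Hoffman--Meeks surfaces.

All of these topologies also occur for minimal surfaces in $\R^3$, where the restrictions are severe.
A properly embedded minimal surface of genus zero with finitely many ends has at most two ends, by L\'opez--Ros \cite{LR} and Collin \cite{Col}.
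With infinitely many ends it is one of Riemann's examples, by Meeks--P\'erez--Ros \cite{MPR2}.
Finite genus excludes having exactly one limit end \cite{MPR1}.
Hoffman and Meeks conjectured that a surface of finite topology and genus $g$ has at most $g+2$ ends.
This leads to the following problem.

\begin{question*}
Which surfaces can be properly embedded as translators with paraboloidal ends?
\end{question*}

A special case was recently raised by Chang and Ooi \cite[Remark 1.2]{CO}, who ask whether an infinite tower of bowls can be desingularized inside a cylinder.
We show that none of the restrictions above persists.

\begin{theorem}\label{thm:main}
Let $S$ be a connected orientable surface with at least three ends.
Suppose that its isolated ends are annular and that it has at most two limit ends.
Then $S$ is diffeomorphic to a properly embedded translator whose isolated ends are all paraboloidal.
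\end{theorem}

In particular, every genus $g\ge0$ occurs with every number $k\ge3$ of ends.
To our knowledge, only the case $k=3$, $g\ge1$ was known.
The bound on limit ends is the one that holds for all properly embedded minimal surfaces \cite{CKMR}.
In genus zero we can also prescribe the ends (Theorem \ref{thm:planar}).
Among surfaces of finite topology, the Question is left open only for two ends and positive genus.
We do not settle that case; Remark \ref{rem:two} explains why our construction cannot produce it.

The proof is a gluing construction, and its framework is borrowed.
Sheets given by Green's functions of the Jacobi operator, with a finite-dimensional correction at each neck, come from the linearized doubling method of Kapouleas \cite{Kap} and Kapouleas--McGrath \cite{KM}.
Stacks of many sheets were built by Wiygul \cite{Wiy}.
The logarithmic forces between necks, and the polygon of necks around a central one, are those of Traizet \cite{Tra}.
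The idea of concatenating finite configurations appears in Morabito--Traizet \cite{MT}.
What is specific to the bowl is an additional confining force, cubic in the position of the neck.
It acts at a scale much larger than any power of the neck size, and it balances configurations that Traizet's equations forbid.
We give all the estimates, with constants independent of the number of sheets.

\subsection{Definitions and Preliminaries}\label{sec:prelim}

The bowl $\Sigma$ is the graph of the radial entire solution $U$ of \eqref{eq:translator} with $U(0)=0$; see \cite{AW,CSS}.
It is strictly convex, and its curvature is bounded together with all derivatives.
The equation $U''/(1+U'^2)+U'/|x|=-1$ gives
\begin{equation}\label{eq:bowl}
\tfrac12|x|\le|DU|\le|x|,\qquad U=-\tfrac14|x|^2-\tfrac1{128}|x|^4+O(|x|^6).
\end{equation}
We denote by $\nu$ the upward unit normal of $\Sigma$, by $\nu_3$ its vertical component, and by $d_q$ the intrinsic distance to a point $q$.

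\begin{definition}[Paraboloidal end]
An end is \emph{paraboloidal of height $h$} if it is represented by the normal graph, over the complement of a compact set in $\Sigma+h\ee_3$, of a function $w$ with $|w|+|\nabla w|+|\nabla^2w|\le Ce^{z/2}$.
A \emph{limit end} is an end that is not isolated in the space of ends.
\end{definition}

On any surface, the linearization of $\cH$ under normal variations is
\[
L=\Delta-\nabla z\cdot\nabla+|A|^2 .
\]
On $\Sigma$ we have $L\nu_3=0$ and $\Delta z=-\nu_3^2$, so that
\[
\cS:=e^{-z/2}Le^{z/2}=\Delta+|A|^2-\tfrac14(1+\nu_3^2).
\]
The positive function $\omega:=e^{-z/2}\nu_3$ solves $\cS\omega=0$.
It is the $\bar g$-normal component of $\ee_3$, so it measures the $\bar g$-distance between nearby vertical translates of $\Sigma$.
By \eqref{eq:bowl}, $\omega\to\infty$ at infinity, and the quadratic terms of $\omega$ cancel at the apex:
\begin{equation}\label{eq:omega}
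\omega=1+\tfrac1{256}|x|^4+O(|x|^6).
\end{equation}

\begin{lemma}[The Jacobi operator of the bowl]\label{lem:bowl}\leavevmode
\begin{enumerate}[\upshape(i)]
\item If $e^{-z/2}E\in C^{0,1/2}(\Sigma)$, there is a unique $w$ with $Lw=E$ and $e^{-z/2}w$ bounded.
It satisfies $\|e^{-z/2}w\|_{C^{2,1/2}}\le C\|e^{-z/2}E\|_{C^{0,1/2}}$.
\item For $q\in\Sigma\cap\{|x|\le2\}$ there is a unique function $G_q$, bounded away from $q$, such that $\cS G_q$ is $-2\pi$ times the Dirac mass at $q$.
It depends continuously on $q$, and all its derivatives are bounded on $\{d_q\ge1\}$.
On $\{d_q\le1\}$,
\[
|G_q+\log d_q|\le C,\qquad |\nabla^i(G_q+\log d_q)|\le C_i\,d_q^{\,1-i}\quad(i\ge1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K>0$ be the Gauss curvature, so that $|A|^2=\nu_3^2-2K$.
From $L\nu_3=0$ one computes
\[
\cS\sqrt{\nu_3}=-\Big(K+\tfrac14|\nabla(z-\log\nu_3)|^2\Big)\sqrt{\nu_3}<0 .
\]
Moreover $\cS1\le\frac34\nu_3^2-\frac14\le-\frac1{16}$ outside the compact set $\{\nu_3\ge\frac12\}$.
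For small $\varepsilon>0$, the bounded positive function $\sqrt{\nu_3}+\varepsilon$ therefore satisfies $\cS(\sqrt{\nu_3}+\varepsilon)\le-c<0$.
Its multiples are barriers for the Dirichlet problems on an exhaustion of $\Sigma$, and the Schauder estimates \cite{GT} give existence and the bound in (i).
A bounded solution of $\cS u=0$ satisfies $|u|\le\varepsilon\omega$ for every $\varepsilon>0$, by the maximum principle.
This gives uniqueness.

For (ii), the function $-\log d_q$ solves the equation near $q$ up to an error $O(1+|\log d_q|)$.
Remove this error by solving a Dirichlet problem in $W^{2,4}\subset C^{1,1/2}$ on a ball around $q$.
Then cut off, and remove the remaining error using (i).
This gives the bounds for $i\le1$, and rescaled Schauder estimates give the others.
Continuity in $q$ follows from uniqueness.
\end{proof}

\section{Existence of Translators with Paraboloidal Ends}

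\subsection{Setup and proof technique}

We take vertical translates of $\Sigma$ that are close to one another, and join consecutive ones by catenoids of size about $\tau$.
Such a neck is in equilibrium, to leading order, when it sits at a critical point of the $\bar g$-distance between the two sheets that it joins.
This distance has two parts.
The first is a multiple of $\omega$, of size $\tau\log(1/\tau)$.
The second comes from the other necks, each of which narrows its own gap and widens the two adjacent gaps by $\tau$ times a Green's function.
By \eqref{eq:omega}, the gradients of the two parts are comparable at distance $(\log(1/\tau))^{-1/4}$ from the apex.
The next two definitions describe the limiting problem at that scale.

\begin{definition}[Stack]
A \emph{stack} consists of the following data.
\begin{enumerate}[(i)]
\item An interval $I\subset\Z$ of \emph{sheets}, finite or infinite. Each $\ell$ with $\ell,\ell+1\in I$ is a \emph{level} and carries a \emph{weight} $c_\ell>0$.
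\item A set $J$ of \emph{necks}. Each neck $j$ has a level $\ell(j)$, and each level has a finite positive number of necks. We write $c_j=c_{\ell(j)}$.
\item An involution $j\mapsto\bar\jmath$ of $J$ that preserves levels.
\end{enumerate}
A family $\xi=(\xi_j)_{j\in J}$ in $\R^2=\mathbb C$ is \emph{symmetric} if $\xi_{\bar\jmath}=\overline{\xi_j}$.
The \emph{force} on the neck $j$ is
\begin{equation}\label{eq:force}
F_j(\xi)=\frac{c_j}{32}|\xi_j|^2\xi_j
+2\sum_{\substack{\ell(i)=\ell(j)\\ i\ne j}}c_i\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^2}
-\sum_{|\ell(i)-\ell(j)|=1}c_i\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^2}.
\end{equation}
\end{definition}

In one case we impose more symmetry.
The \emph{periodic stack} has $I=\Z$, one neck on each level, and all weights equal to $1$.
For this stack, a family is called symmetric if it is real and $\xi_{\ell+1}=-\xi_\ell$.

We need zeros of $F$ that survive small errors.
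Spaces of families always carry the product topology.

\begin{definition}[Balanced stack]
A stack with at least one level is \emph{$N$-balanced} if each level has at most $N$ necks and weight in $[1/N,N]$, and if the following holds.
There are a nonempty compact convex set $\cB$ of symmetric families, and a continuous injective linear map $T$ on symmetric families, such that for every $\xi\in\cB$:
\begin{enumerate}[(B1)]
\item $|\xi_j|\le N$, and $|\xi_i-\xi_j|\ge1/N$ whenever $i\ne j$ and $|\ell(i)-\ell(j)|\le1$;
\item $\xi-T(F(\xi)+e)\in\cB$ for every symmetric family $e$ with $\sup_j|e_j|\le1/N$.
\end{enumerate}
It is \emph{balanced} if it is $N$-balanced for some $N$.
\end{definition}

A finite stack is balanced if $F$ has a nondegenerate zero among symmetric families: take for $\cB$ a small ball around the zero, and for $T$ the inverse of $DF$ there.

The \emph{model surface} of a stack is obtained from planes indexed by $I$, by joining the planes $\ell$ and $\ell+1$ with one tube for each neck of level $\ell$.
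The main step of the proof is the following.

\begin{proposition}\label{prop:glue}
For every $N$ there is $\tau_0>0$ with the following property.
Take an $N$-balanced stack, a number $0<\tau<\tau_0$, and heights $(h_\ell)_{\ell\in I}$ with
\[
h_{\ell+1}-h_\ell=2c_\ell\,\tau\log(1/\tau).
\]
Then the model surface can be properly embedded as a translator, in such a way that the end of its $\ell$-th plane is paraboloidal of height $h_\ell$.
For the periodic stack, the translator is invariant under the screw motion $(x,z)\mapsto(-x,z+h_1-h_0)$.
\end{proposition}

We produce balanced stacks in \S\ref{sec:balance} and approximate solutions in \S\ref{sec:approx}.
In \S\ref{sec:solve} we solve \eqref{eq:translator} up to four obstructions for each neck.
Two of them are computed by a first variation argument in \S\ref{sec:force}, and all are removed by a fixed point argument in \S\ref{sec:exist}.

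\subsection{Balancing the necks}\label{sec:balance}

We will use the following observation twice.
Let $0<4p_-<p_+$, and let $f$ be a bounded function of $p\in[p_-,p_+]$ and possibly of other variables.
Suppose that $f\le-\mu<0$ for $p\le2p_-$, and that $f\ge\mu$ for $p\ge p_+/2$.
If $0<\theta\le p_-/(\sup|f|+\mu)$, then
\begin{equation}\label{eq:box}
p-\theta(f+e)\in[p_-,p_+]\qquad\text{whenever }|e|\le\mu .
\end{equation}
Indeed, the step has length at most $p_-$, and near each endpoint it points inward.

\begin{lemma}[Chains]\label{lem:chain}
A stack with at least two levels, one neck on each level, and weights in $[1/N,N]$ is $N'$-balanced, where $N'$ depends only on $N$.
The periodic stack is balanced.
\end{lemma}

\begin{proof}
Put $\xi_\ell=(-1)^\ell p_\ell$ with $p_\ell>0$.
Then $F_\ell=(-1)^\ell f_\ell$, where
\[
f_\ell=\frac{c_\ell}{32}p_\ell^3-\sum_{\pm}\frac{c_{\ell\pm1}}{p_\ell+p_{\ell\pm1}}
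\]
and the sum has one or two terms.
Choose $p_+$ so large that $f_\ell\ge1$ whenever $p_\ell\ge p_+/2$.
Then choose $p_-$ so small that $f_\ell\le-1/(4Np_+)$ whenever $p_\ell\le2p_-$ and $p_{\ell\pm1}\le p_+$.
Let $\cB$ consist of the symmetric families with all $p_\ell\in[p_-,p_+]$.
By \eqref{eq:box}, a small multiple of the identity serves as $T$.
\end{proof}

\begin{lemma}[Polygons]\label{lem:polygon}
Let $g\ge1$ and $c>g$.
The stack with three sheets, having $g+1$ necks of weight $1$ on one level and a single neck of weight $c$ on the other, is balanced.
\end{lemma}

\begin{proof}
Let $n=g+1$.
Denote the position of the single neck by $\xi_*$, and index the others by $j\in\Z/n\Z$, with $\bar\jmath=-j$.
For $\xi_j\neq 0$, the equations $F=0$ are equivalent to
\[
\frac{|\xi_j|^4}{32}+2\sum_{i\ne j}\frac{\xi_j}{\xi_j-\xi_i}-\frac{c\,\xi_j}{\xi_j-\xi_*}=0,
\qquad
\frac{c}{32}|\xi_*|^2\overline{\xi_*}+\sum_j\frac1{\xi_j-\xi_*}=0 .
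\]
They are solved by $\xi_*=0$ and $\xi_j=Re^{\mathrm i\theta_j}$, where $\theta_j=2\pi j/n$ and $R^4=32(c-g)$.
We show that this zero is nondegenerate.
A symmetric variation has the form $\dot\xi_*=R\alpha_*$, $\dot\xi_j=\xi_j\alpha_j$, with $\alpha_*$ real and $\alpha_{-j}=\overline{\alpha_j}$.
The linearized equations are
\begin{equation}\label{eq:lin}
4(c-g)\operatorname{Re}\alpha_j+(\cM\alpha)_j=c\,\alpha_*e^{-\mathrm i\theta_j},
\qquad
\sum_je^{-\mathrm i\theta_j}\alpha_j=\alpha_*\sum_je^{-2\mathrm i\theta_j},
\end{equation}
where $(\cM\alpha)_j=2\sum_{i\ne j}(\alpha_j-\alpha_i)\,|e^{\mathrm i\theta_j}-e^{\mathrm i\theta_i}|^{-2}$.
The matrix $\cM$ is real, symmetric and nonnegative.
Its kernel consists of the constants, and it acts on $(e^{\pm\mathrm i\theta_j})$ as multiplication by $g$.
Since $\operatorname{Im}\alpha_j$ is odd in $j$, the first equation gives
\[
\operatorname{Re}\alpha_j=\frac{c\,\alpha_*\cos\theta_j}{4c-3g},\qquad
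\operatorname{Im}\alpha_j=-\frac{c\,\alpha_*\sin\theta_j}{g}.
\]
If $n\ge3$, the second equation in \eqref{eq:lin} becomes $\alpha_*\big(\frac1{4c-3g}-\frac1g\big)=0$.
If $n=2$, it becomes $\alpha_*\big(\frac c{4c-3}-1\big)=0$.
As $c>g$, in both cases $\alpha_*=0$, and then all $\alpha_j$ vanish.
\end{proof}

\begin{lemma}[Joining stacks]\label{lem:join}
Consider a sequence of finite $N$-balanced stacks, indexed by an interval of $\Z$.
The last one, if there is a last one, may instead be a single sheet.
Place them on top of one another, and insert between consecutive ones a new level with one neck.
For a suitable weight of the new levels, the resulting stack is balanced.
\end{lemma}

\begin{proof}
Give each new level the weight $\varepsilon^4$, and place its neck at the real position $p/\varepsilon$.
No two new levels are adjacent.
Let $\hat c\in[1/N,2N^2]$ be the total weight of the necks on the levels adjacent to a new one.
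The force on the new neck is
\[
\varepsilon\big(f(p)+O(\varepsilon)\big),\qquad f(p)=\frac{p^3}{32}-\frac{\hat c}{p},
\]
and the forces on the old necks change by $O(\varepsilon^5)$, uniformly for $p$ in compact subsets of $(0,\infty)$.
Choose $p_\pm$ and $\theta$, depending only on $N$, so that \eqref{eq:box} holds for $f$ with $\mu=1$.
Let $\cB$ be the product of the old sets and of the intervals $p\in[p_-,p_+]$.
Let $T$ act as before on each old stack, and as multiplication by $\theta\varepsilon^{-2}$ on each new neck.
If $\varepsilon$ is small in terms of $N$, then (B2) holds for $\sup|e_j|\le\varepsilon/2$, and (B1) holds with a larger constant.
\end{proof}

\subsection{Stacking translators}\label{sec:approx}

Fix an $N$-balanced stack, and put
\[
\Lambda=\log(1/\tau),\qquad\delta=\Lambda^{-1/4},\qquad\eta_\ell=2c_\ell\tau\Lambda,\qquad r_0=\tau^{3/4}.
\]
From now on $\tau$ is small, and all constants depend only on $N$.
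We write $a=O^*(b)$ when $|a|\le\Lambda^Cb$.
For a function on an annulus of radius $r$, this notation includes the same bound for $r^i|\nabla^ia|$, for each fixed $i$.
We fix a smooth cutoff $0\le\psi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The approximate solution depends on the parameters
\begin{equation}\label{eq:param}
\xi\in\cB,\qquad|\tau_j-c_j\tau|\le\delta\tau,\qquad|\sigma_j|\le\tau\qquad(j\in J).
\end{equation}
These will be the positions, the waist radii, and the axial shifts of the necks.
We require them to be invariant under the symmetries of the stack, namely the reflection $x\mapsto\bar x$ and, in the periodic case, the screw motion.
Every construction below commutes with these symmetries.

Let $\Sigma_\ell=\Sigma+h_\ell\ee_3$.
We transplant the objects of \S\ref{sec:prelim} to $\Sigma_\ell$, and write $\zeta=z-h_\ell\le0$ there.
For a neck $j$ of level $\ell$, let $q_j^-$ be the point of $\Sigma_\ell$ over $\delta\xi_j$.
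The \emph{axis} of $j$ is the line normal to $\Sigma_\ell$ at $q_j^-$.
It meets $\Sigma_{\ell+1}$ at a nearby point $q_j^+$, and
\[
\hat\eta_j:=|q_j^+-q_j^-|=\eta_\ell\big(1+O(\delta^2)\big).
\]
We denote by $r$ the distance to the axis, and by $t$ the upward coordinate along it that vanishes at $q_j^-$.

The points $q_j^\pm$ are the \emph{poles}.
By (B1), each $\Sigma_\ell$ carries at most $2N$ poles, at mutual distances at least $\delta/(2N)$.
For $q=q_j^\pm$, define on the corresponding sheet
\[
\Gamma_j^\pm=e^{(z-z(q))/2}\,G_q,\qquad\chi_j^\pm=e^{(z-z(q))/2}\,\psi(10Nd_q/\delta).
\]
Thus $\Gamma_j^\pm$ is the Green's function of $L$.
The functions $\chi_j^\pm$ have disjoint supports, and $L\chi_j^\pm=O^*(1)$.
On $\Sigma_\ell$ put
\[
w_\ell^0=\sum_{\ell(j)=\ell}\tau_j\Gamma_j^--\sum_{\ell(j)=\ell-1}\tau_j\Gamma_j^+ .
\]
By Lemma \ref{lem:bowl} there are constants $a_j^\pm=O(\tau\log\Lambda)$ such that, for $q=q_j^\pm$,
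\begin{equation}\label{eq:expand}
w^0=\pm\tau_j\log d_q+a_j^\pm+O^*(\tau d_q)\qquad\text{on }\{\tau\le d_q\le\delta/(10N)\}.
\end{equation}

Let $\cC_j$ be the catenoid $r=\tau_j\cosh((t-t_j)/\tau_j)$, where $t_j=\frac12(\hat\eta_j+a_j^++a_j^-)+\sigma_j$.
Its two halves are the graphs
\begin{equation}\label{eq:cat}
t=t_j\pm\tau_j\log(2r/\tau_j)+O^*(\tau^3r^{-2}),\qquad r\ge r_0 .
\end{equation}
The constant terms of \eqref{eq:expand} and \eqref{eq:cat} differ by the \emph{mismatches}
\[
m_j^-=a_j^--t_j+\tau_j\log(2/\tau_j),\qquad
m_j^+=\hat\eta_j+a_j^+-t_j-\tau_j\log(2/\tau_j).
\]
They satisfy
\begin{equation}\label{eq:mismatch}
m_j^++m_j^-=-2\sigma_j,\qquad
m_j^+-m_j^-=2\Lambda(c_j\tau-\tau_j)+O(\Lambda\delta^2\tau).
\end{equation}
In particular $m_j^\pm=O(\Lambda\delta\tau)$.
We cancel them by setting
\[
w_\ell=w_\ell^0-\sum m_j^\pm\chi_j^\pm,
\]
where the sum runs over the poles of $\Sigma_\ell$.
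Near $q_j^\pm$, the surface $\Sigma_\ell$ or $\Sigma_{\ell+1}$ is a graph $t=\text{const}+O(r^2+\eta_\ell r)$.
The normal graphs of $w_\ell$ and $w_{\ell+1}$ therefore have the form
\begin{equation}\label{eq:sheet}
t=t_j\pm\tau_j\log(2r/\tau_j)+O^*(r^2),\qquad r_0\le r\le\tau^{1/20}.
\end{equation}

We define $M_0$ to be the catenoid $\cC_j$ for $r\le r_0$, and the normal graph of $w_\ell$ outside the regions $r\le2r_0$ around its poles.
For $r_0\le r\le2r_0$ we interpolate between the graphs \eqref{eq:cat} and \eqref{eq:sheet}, using $\psi(r/r_0)$.
These graphs differ by $O^*(\tau^{3/2})$ there.
The surface $M_0$ is diffeomorphic to the model surface of the stack.

For $R\le\tau^{1/20}$, let $\cN_j(R)\subset M_0$ be the annulus $\{r\le R\}$ around the waist of $\cC_j$.
We identify it with part of $\cC_j$ by projecting along the axis.
We call $\cN_j(2r_0)$ the \emph{core} of the neck.
The part of $M_0$ outside the cores splits into \emph{sheets}, which we identify with parts of the surfaces $\Sigma_\ell$.
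Let $\psi_\beta$ be the function equal to $\psi(r/\tau^\beta)$ on each $\cN_j(2\tau^\beta)$, and to zero elsewhere.

On the cores put $\rho=r$ and $\zeta=0$.
On the sheets let $\rho$ be the minimum of $1$ and the distance to the poles.
After rescaling by $1/\rho(p)$, the ball $B_p\subset M_0$ of radius $\rho(p)/4$ around $p$ has uniformly bounded geometry.
Measuring H\"older norms in the rescaled metric, we set
\[
\|\phi\|_{k,\gamma}=\sup_{p\in M_0}\rho(p)^{-\gamma}e^{-\zeta(p)/2}\|\phi\|_{C^{k,1/2}(B_p)},\qquad
\|\cdot\|_X=\|\cdot\|_{2,1/2},\quad\|\cdot\|_Y=\|\cdot\|_{0,-3/2}.
\]

For a normal field $\phi$ on $M_0$, let $M_\phi$ be its normal graph.
We regard $\cH$ of $M_\phi$ as a normal field $\cH(\phi)$ on $M_0$, by identifying the unit normals.
On the sheets, we identify normal fields with functions by means of the upward normal.
Finally, put $\cK_j^\pm=(1-\psi_{2/3})L\chi_j^\pm$, where $L$ is the operator of the bowl.

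\begin{lemma}[The error]\label{lem:error}
We have
\[
\cH(\phi)=-\sum m_j^\pm\cK_j^\pm+E_0+L_{M_0}\phi+Q(\phi),
\]
where $\|E_0\|_Y=O^*(\tau^{9/8})$, $Q(0)=0$, and
\begin{equation}\label{eq:quad}
\|Q(\phi)-Q(\phi')\|_Y\le C\tau^{-1/2}\big(\|\phi\|_X+\|\phi'\|_X\big)\|\phi-\phi'\|_X
\end{equation}
whenever $\|\phi\|_X,\|\phi'\|_X\le\tau$.
\end{lemma}

\begin{proof}
On a core, $M_0$ is minimal for $r\le r_0$, and has mean curvature $O^*(\tau^{3/2}r_0^{-2})=O^*(1)$ for $r_0\le r\le 2r_0$.
The term $\ee_3^\perp$ is bounded.
The cores therefore contribute $O^*(r_0^{3/2})=O^*(\tau^{9/8})$ to $\|E_0\|_Y$.

On a sheet, $\cH(0)$ is the sum of $Lw_\ell=-\sum m_j^\pm L\chi_j^\pm$ and of terms of higher order in $w_\ell$.
Replacing $L\chi_j^\pm$ by $\cK_j^\pm$ costs $O^*(\tau^2)$.
To bound the higher-order terms, rescale a ball of radius comparable to $\rho$ to unit size, and let $f=w_\ell/\rho=O^*(\tau\rho^{-1}e^{\zeta/2})$.
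The operator $\rho\cH$ on normal graphs differs by $O(\rho)$ from the mean curvature operator over a plane, which is odd in $f$.
Its nonlinear part is therefore $O(\rho\|f\|^2+\|f\|^3)$.
This contributes
\[
O^*\big(\tau^2\rho^{-1/2}+\tau^3\rho^{-5/2}\big)=O^*(\tau^{9/8})
\]
to $\|E_0\|_Y$, since $\rho\ge r_0$.

For \eqref{eq:quad}, rescale $B_p$ in the same way.
The field $\phi/\rho$ has norm at most $\rho^{-1/2}e^{\zeta/2}\|\phi\|_X$, and $\rho Q$ is at least quadratic in it, with bounded coefficients.
The estimate follows from $\rho\ge\tau/C$ and $\zeta\le0$.
\end{proof}

\subsection{Solving the equation up to obstructions}\label{sec:solve}

For a vector $\lambda$ orthogonal to the axis of $j$, let $\lambda^\perp$ be its component normal to $\cC_j$, and put
\[
\kappa_j(\lambda)=\tau_j^{-3/2}\,\psi\big(r/(2\tau_j)\big)\,\lambda^\perp .
\]
On the complete catenoid $\cC_j$ we use the norms $\|\cdot\|_{k,\gamma}$ with $\rho=r$ and $\zeta=0$.

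\begin{lemma}[The catenoid]\label{lem:cat}
There is a linear map $E\mapsto(f,\lambda)$, defined for compactly supported $E\in C^{0,1/2}(\cC_j)$, such that
\[
(\Delta+|A|^2)f+\kappa_j(\lambda)=E,\qquad|\lambda|\le C\|E\|_{0,-3/2},
\]
and $\|f\|_{2,\gamma}\le C_\gamma\|E\|_{0,\gamma-2}$ for every $\gamma\in(0,1)$.
\end{lemma}

\begin{proof}
By scaling we may take $\tau_j=1$ and $t_j=0$.
In the coordinates $(t,\theta)$, with $r=\cosh t$, the equation reads
\[
(\partial_t^2+\partial_\theta^2+2\sech^2t)f=e:=r^2\big(E-\kappa_j(\lambda)\big).
\]
Assume $\|E\|_{0,\gamma-2}\le1$.
Choose $\lambda$ so that $e$ is orthogonal to $\sech t\cos\theta$ and $\sech t\sin\theta$.
Since $\gamma<1$, we have $|\lambda|\le C_\gamma$ and $|e|\le C_\gamma r^\gamma$.
We solve for three groups of Fourier modes in $\theta$, by formulas that do not depend on $\gamma$.

In the mode $0$ we take $f(0)=f'(0)=0$.
The homogeneous solutions are $\tanh t$ and $1-t\tanh t$, so the Duhamel kernel is bounded by $2+|t-t'|$.
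Since $\gamma>0$, this gives $|f|\le C_\gamma r^\gamma$.

In the modes $\pm1$ we take
\[
f(t)=\sech t\int_0^t\cosh^2t'\int_{-\infty}^{t'}e(t'')\sech t''\,dt''\,dt' .
\]
By the choice of $\lambda$, the inner integral is $O(\cosh^{\gamma-1}t')$ at both ends, and again $|f|\le C_\gamma r^\gamma$.

On the remaining modes the operator is coercive, and we take the solution in $H^1(\R\times\mathbb S^1)$.
Its norm $y(t)$ in $L^2(\mathbb S^1)$ satisfies $y''\ge2y-C_\gamma r^\gamma$ weakly.
Since $(r^\gamma)''\le r^\gamma$, the maximum principle gives $y\le C_\gamma r^\gamma$.
Interior elliptic estimates finish the proof.
\end{proof}

\begin{lemma}[The linear problem]\label{lem:linear}
There is a linear map $\mathcal R:E\mapsto(\phi,b,\lambda)$ such that
\[
L_{M_0}\phi+\sum b_j^\pm\cK_j^\pm+\sum\kappa_j(\lambda_j)=E,\qquad
\|\phi\|_X+\sup|b_j^\pm|+\sup|\lambda_j|\le\Lambda^C\|E\|_Y .
\]
\end{lemma}

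\begin{proof}
Let $\|E\|_Y\le1$.
We first construct an approximate solution, treating $\psi_{1/2}E$ on the catenoids and $(1-\psi_{1/2})E$ on the sheets.

On each $\cC_j$, apply Lemma \ref{lem:cat} to $\psi_{1/2}E$, and call the result $(f_j,\lambda_j)$.
The datum is supported in $\{r\le2\tau^{1/2}\}$.
Taking $\gamma=\frac12$ and $\gamma=\frac14$, we get
\begin{equation}\label{eq:neckbound}
|\lambda_j|+\|f_j\|_{2,1/2}\le C,\qquad\|f_j\|_{2,1/4}\le C\tau^{1/8}.
\end{equation}

On each $\Sigma_\ell$, solve $Lf^\ell=(1-\psi_{1/2})E$ by Lemma \ref{lem:bowl}.
Split the datum into a part supported in $\{|x|\ge1\}$, to which we apply (i), and a part supported in $\{|x|\le2\}$, which we integrate against the Green's function.
The second part is bounded by $C\rho^{-3/2}$ and vanishes for $\rho\le\tau^{1/2}/2$.
The Green's function has gradient $O(1/d_q)$.
Hence $|f^\ell|\le Ce^{\zeta/2}$ everywhere, and
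\[
|\nabla f^\ell|\le C\max(\rho,\tau^{1/2})^{-1/2}\qquad\text{on }\{|x|\le1\}.
\]
Let $b_j^\pm$ be the value of $f^\ell$ at the pole $q_j^\pm$, and put $\tilde f^\ell=f^\ell-\sum b_j^\pm\chi_j^\pm$.
This function vanishes at the poles, and within distance $\delta/(10N)$ of them
\begin{equation}\label{eq:sheetbound}
|\tilde f^\ell|\le C\rho\max(\rho,\tau^{1/2})^{-1/2}.
\end{equation}
Elsewhere $\rho\ge\delta/(10N)$.
The Schauder estimates now give $\|\tilde f^\ell\|_X=O^*(1)$.

Set $\phi=\psi_{1/4}\sum_jf_j+(1-\psi_{2/3})\sum_\ell\tilde f^\ell$.
Then $(\phi,b,\lambda)$ solves the equation up to four errors, with the following $Y$-norms.
\begin{enumerate}[(a)]
\item The commutator with $\psi_{1/4}$ is supported where $r\sim\tau^{1/4}$. By \eqref{eq:neckbound} it is $O(\tau^{1/16})$.
\item The commutator with $\psi_{2/3}$ is supported where $r\sim\tau^{2/3}$. By \eqref{eq:sheetbound} and the Schauder estimates it is $O^*(\tau^{1/12})$.
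\item On $\cN_j(2\tau^{1/4})$, we replaced $L_{M_0}$ by the Jacobi operator of $\cC_j$. By \eqref{eq:cat} and \eqref{eq:sheet}, the rescaled coefficients differ by $O^*(r)$, drift term included. This error is $O^*(\tau^{1/4})$.
\item Where $\psi_{2/3}\neq1$, we replaced $L_{M_0}$ by the operator of the bowl. The rescaled coefficients differ by $O^*(\tau/\rho)$. This error is $O^*(\tau^{1/3})$.
\end{enumerate}
The total error has norm at most $\frac12$ for small $\tau$, and a Neumann series gives $\mathcal R$.
\end{proof}

By Lemmas \ref{lem:error} and \ref{lem:linear}, the equation $(\phi,b,\lambda)=-\mathcal R(E_0+Q(\phi))$ can be solved by contraction in the ball $\|\phi\|_X\le\tau^{10/9}$.
For each choice of the parameters \eqref{eq:param} we thus obtain a solution of
\begin{equation}\label{eq:reduced}
\cH(\phi)=-\sum(m_j^\pm+b_j^\pm)\cK_j^\pm-\sum\kappa_j(\lambda_j),
\qquad\|\phi\|_X\le\tau^{10/9},\quad|b_j^\pm|\le\tau^{10/9}.
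\end{equation}

This solution depends continuously on the parameters, in the following sense: each $b_j^\pm$, and the surface $M_\phi$ in $C^2$ on each compact part, are continuous for the product topology.
Indeed, the solution operators of Lemmas \ref{lem:bowl} and \ref{lem:cat} are continuous under locally uniform convergence of bounded data, by uniqueness or by their formulas.
Each step of the Neumann series and of the contraction couples a sheet only to its neighbours.
Both iterations converge uniformly in the parameters.

\subsection{The force on a neck}\label{sec:force}

The bound on $\phi$ is too crude to determine $\lambda_j$ directly.
We use instead the first variation of $\bar g$-area along a vector field that is tangent to the bowl and almost Killing.

Fix a neck $j$ of level $\ell$.
Translate so that $h_\ell=0$, and write $q=q_j^-$.
Let $\tilde y\in T_q\Sigma$ be normal coordinates for the metric that $\bar g$ induces on $\Sigma$, and let $D(\tilde y)=1+O(|\tilde y|^2)$ be their area density.
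In the smooth coordinates
\[
y=\tilde y\,\Big(2\int_0^1\vartheta\,D(\vartheta\tilde y)\,d\vartheta\Big)^{1/2},
\]
this metric is $\mathrm{Id}+O(|y|^2)$ and has determinant $1$.
Extend them to Fermi coordinates $(y,s)$, where $s$ is the signed $\bar g$-distance to $\Sigma$, positive above it.
Then $\bar g=ds^2+\bar g_s$, and since $\Sigma$ is $\bar g$-minimal,
\begin{equation}\label{eq:fermi}
\begin{aligned}
\det\bar g_s&=1+O(s^2),&\qquad\partial_y\det\bar g_s&=O(s^2),\\
\bar g_s&=\mathrm{Id}+O(|y|^2+|s|),&\partial_y\bar g_s&=O(|y|+|s|).
\end{aligned}
\end{equation}

Put $r_1=\tau^{1/18}$ and $\tau_j^*=e^{-z(q)/2}\tau_j$.
Let $\Omega\subset M_\phi$ be the annulus $\{|y|\le r_1\}$ around the waist of the neck.
For $v\in\R^2$, let $Z_v$ be the constant vector field in the coordinates $y$ whose value at $q$ projects vertically to $v$.
We define $\widetilde F_j\in\R^2$ by
\begin{equation}\label{eq:Ftilde}
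\int_\Omega\bar g(\vec H_{\bar g},Z_v)\,dA_{\bar g}=-\frac{2\pi\tau\tau_j^*}{\delta}\,\widetilde F_j\cdot v,
\end{equation}
where $\vec H_{\bar g}=e^z\cH$ is the mean curvature vector of $M_\phi$ for $\bar g$.

\begin{lemma}\label{lem:force}
If $\|\phi\|_X\le\tau^{10/9}$, then $\widetilde F_j=F_j(\xi)+O(\delta)$.
\end{lemma}

\begin{proof}
Let $|v|=1$ and $Z=Z_v$.
On a plane with unit normal $(n',n_3)$ in the coordinates $(y,s)$, the ratio $W$ of $\bar g$-area to coordinate area is given by
$W^2=\det\bar g_s\,\big(n_3^2+\bar g_s^{-1}(n',n')\big)$.
The flow of $Z$ preserves coordinate area and coordinate normals.
The first variation formula therefore gives
\begin{equation}\label{eq:firstvar}
\int_\Omega\bar g(\vec H_{\bar g},Z)\,dA_{\bar g}
=\int_{\partial\Omega}\bar g(\mu,Z)-\int_\Omega\partial_ZW\,dA_{\rm coord},
\end{equation}
where $\mu$ is the outward conormal.

\emph{Step 1: the interior term.}
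On $\Omega$ we have $|s|=O^*(\tau)$, $|y|=O^*(\rho)$ and $|n'|=O^*(\tau/\rho)$.
On the sheets this follows from the bounds on $w_\ell$, $w_{\ell+1}$ and $\eta_\ell$.
On the core it follows from the shape of the catenoid, because the level sets of $s$ are orthogonal to the axis up to an angle $O(r+|s|)$, and $r\le\tau/r$ there.
The field $\phi$ changes the position by $O(\tau^{10/9})$ and the normal by $O(\tau^{10/9}\rho^{-1/2})$, which does not affect these bounds.
By \eqref{eq:fermi},
\[
|\partial_ZW|\le C\big(s^2+(|y|+|s|)|n'|^2\big)=O^*(\tau^2/\rho).
\]
The last integral in \eqref{eq:firstvar} is thus $O^*(\tau^2r_1)$.

\emph{Step 2: the boundary curves.}
Near $\{|y|=r_1\}$, the annulus $\Omega$ consists of two graphs $s=u^-(y)$ and $s=u^+(y)$.
For $p\in\Sigma$ near $q$ and small $\eta,w$, the point $p+\eta\ee_3+w\nu(p)$ has coordinates
\[
y=y(p)+O(|\eta|+w^2),\qquad s=\eta\,\omega(p)+e^{-z(p)/2}w+O(\eta^2+w^2),
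\]
and these expansions can be differentiated.
Transplant $w_{\ell+1}$ to $\Sigma$ by translation.
Then $Du^-$ and $Du^+$ agree with the differentials of
\[
e^{-z/2}w_\ell\qquad\text{and}\qquad\eta_\ell\,\omega+e^{-z/2}w_{\ell+1},
\]
up to an error $O^*(\tau^2r_1^{-2})+O(\tau^{10/9}r_1^{-1/2})=o(\tau)$.
The functions $e^{-z/2}\chi_j^\pm$ are constant near the poles, so the mismatches do not contribute.
The transplanted pole $q_j^+$ lies within $O(\eta_\ell)$ of $q$.
Also, the differential of $\log(d_q/|y|)$ is bounded.
By Lemma \ref{lem:bowl}(ii), we conclude that on $\{|y|=r_1\}$
\begin{equation}\label{eq:Du}
Du^\pm=\pm\tau_j^*\frac{y}{|y|^2}+B^\pm+O(\tau).
\end{equation}
Here $B^\pm=O(\tau/\delta)$ is the differential at $q$ of the terms that are smooth there, namely the Green's functions of the other poles and, for $B^+$, the function $\eta_\ell\omega$.

Each other neck $i$ of level $\ell$ contributes a Green's function to both $B^+$ and $B^-$, and each neck of level $\ell\pm1$ contributes to one of them.
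The derivative of such a Green's function along $Z$ at $q$ is
\[
-\frac1\delta\Big(\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^2}\cdot v+O(\delta)\Big).
\]
Its total coefficient in $B^+-B^-$ is $-2c_i\tau(1+O(\delta))$ if $\ell(i)=\ell$, and $c_i\tau(1+O(\delta))$ if $\ell(i)=\ell\pm1$.
By \eqref{eq:omega} and $\Lambda\delta^4=1$,
\[
\eta_\ell\,\partial_Z\omega(q)=\frac\tau\delta\Big(\frac{c_j}{32}|\xi_j|^2\xi_j\cdot v+O(\delta^2)\Big).
\]
Comparing with \eqref{eq:force}, we find
\begin{equation}\label{eq:B}
(B^+-B^-)\cdot Z=\frac\tau\delta\big(F_j(\xi)\cdot v+O(\delta)\big).
\end{equation}

\emph{Step 3: the boundary term.}
The area integrand of a graph $s=u(y)$ is
\[
P(y,u,p)=(\det\bar g_u)^{1/2}\big(1+\bar g_u^{-1}(p,p)\big)^{1/2},\qquad p=Du .
\]
With $n=y/|y|$, the contribution of its boundary curve to \eqref{eq:firstvar} is
\[
\int_{|y|=r_1}\big(P\;Z\cdot n-\partial_Zu\;\partial_pP\cdot n\big).
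\]
We have $u^\pm=O^*(\tau)$ and $Du^\pm=O^*(\tau/r_1)$.
By \eqref{eq:fermi}, we may replace $P$ by $1+\frac12|Du|^2$ and $\partial_pP$ by $Du$, at a cost $O^*(\tau^2r_1)$.
Now insert \eqref{eq:Du}.
The constant $1$ and the terms quadratic in $\tau_j^*$ are multiples of $Z\cdot n$, which integrates to zero.
The terms without $\tau_j^*$ contribute $O^*(\tau^2r_1)$.
What remains is
\[
\mp2\pi\tau_j^*\,B^\pm\cdot Z+O(\tau^2).
\]
The left side of \eqref{eq:firstvar} therefore equals $-2\pi\tau_j^*(B^+-B^-)\cdot Z+O(\tau^2)$.
Together with \eqref{eq:B}, this proves the lemma.
\end{proof}

\subsection{Existence of translators with paraboloidal ends}\label{sec:exist}

We can now remove the obstructions in \eqref{eq:reduced}.

\begin{proof}[Proof of Proposition \ref{prop:glue}]
The symmetric parameters \eqref{eq:param} form a compact convex set in the product topology.
Put $\beta_j^\pm=m_j^\pm+b_j^\pm$, and consider the continuous map
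\[
\xi\mapsto\xi-T\widetilde F,\qquad
\tau_j\mapsto\tau_j+\frac{\beta_j^+-\beta_j^-}{2\Lambda},\qquad
\sigma_j\mapsto\sigma_j+\frac{\beta_j^++\beta_j^-}{2}.
\]
By Lemma \ref{lem:force} and (B2), the new $\xi$ lies in $\cB$.
By \eqref{eq:mismatch} and \eqref{eq:reduced}, the new $\tau_j$ is $c_j\tau+O(\delta^2\tau)$ and the new $\sigma_j$ is $O(\tau^{10/9})$.
So for small $\tau$ the map sends the parameter set to itself.
By the Schauder--Tychonoff theorem it has a fixed point, at which $\beta_j^\pm=0$ and $\widetilde F_j=0$ for all $j$.

At this fixed point, $\cH(\phi)=-\sum\kappa_j(\lambda_j)$.
Each $\lambda_j$ is tangent to $\Sigma_{\ell(j)}$ at $q_j^-$, so in \eqref{eq:Ftilde} we may choose $v$ with $Z_v(q_j^-)=\lambda_j$.
On the support of $\kappa_j$, after rescaling by $1/\tau_j$, the surface $M_\phi$ is $C^1$-close to the unit catenoid $\cC$, and $Z_v=\lambda_j+o(|\lambda_j|)$.
The equation $\widetilde F_j=0$ thus gives
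\[
\int_{\cC}\psi(r/2)\,|\lambda_j^\perp|^2=o(|\lambda_j|^2).
\]
Hence $\lambda_j=0$.
So $M=M_\phi$ is a translator, and it is smooth by elliptic regularity.
It has the symmetries of the stack.
Outside a compact set, its $\ell$-th sheet is the normal graph over $\Sigma_\ell$ of a function of size $O(\tau\Lambda e^{\zeta/2})$ in $C^2$.
The corresponding end is therefore paraboloidal of height $h_\ell$.

It remains to show that $M$ is properly embedded.
Consider the function $\mathsf h=z-U(x)$, which equals $h_\ell$ on $\Sigma_\ell$.
By \eqref{eq:bowl}, a small displacement of length $a$ changes $\mathsf h$ by at most $C(1+|x|)a$.
Near the poles, a displacement $w\nu$ changes it by $(1+o(1))w$.
The field $\phi$ changes $\mathsf h$ by $o(\tau)$.

On a sheet, within distance $\delta/(10N)$ of the pole $q_j^\pm$, we get from \eqref{eq:expand}
\[
-o(\tau\Lambda)\le\mp w_\ell\le\tau_j\log(1/r_0)+o(\tau\Lambda)=\big(\tfrac38+o(1)\big)\eta_{\ell(j)} .
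\]
Elsewhere $|w_\ell|=o(\tau\Lambda)e^{\zeta/2}$.
Setting $\eta_\ell=\tau\Lambda$ when $\ell$ is not a level, we obtain
\begin{equation}\label{eq:heights}
-\tfrac25\eta_{\ell-1}<\mathsf h-h_\ell<\tfrac25\eta_\ell\qquad\text{on the $\ell$-th sheet of $M$.}
\end{equation}
Similarly, by \eqref{eq:cat},
\begin{equation}\label{eq:coreheights}
\big|\mathsf h-h_\ell-\tfrac12\eta_\ell\big|\le\big(\tfrac18+o(1)\big)\eta_\ell\qquad\text{on each core of level $\ell$.}
\end{equation}

Each sheet is embedded, being a small normal graph over part of a bowl.
Each annulus $\cN_j(4r_0)$ remains embedded, since it is a perturbation of $\cC_j$ of size $o(\tau)$ and slope $o(1)$.
By \eqref{eq:heights} and \eqref{eq:coreheights}, different sheets are disjoint, cores of different levels are disjoint, and a core can meet only the two sheets that it joins.
Near the core, these two sheets are part of $\cN_j(4r_0)$.
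Cores of the same level are at distance at least $\delta/C$ from each other.
Hence $M$ is embedded.
Finally, $\mathsf h$ is bounded on compact sets, so a compact set meets only finitely many sheets and cores.
Each of these is proper, and so is $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:glue}, it suffices to find a balanced stack whose model surface is $S$.
If the level $\ell$ has $n_\ell$ necks, the model surface has genus $\sum(n_\ell-1)$.
It has one annular end for each sheet, and one limit end for each direction in which $I$ is infinite.
For every $g\ge0$, Lemma \ref{lem:chain} or Lemma \ref{lem:polygon} gives a balanced stack $\mathsf S_g$ with three sheets and genus $g$.

Suppose that $S$ has finitely many ends, say $k$.
They are all annular, so $S$ has finite genus $g$.
We start from $\mathsf S_g$ and add a single sheet $k-3$ times, using Lemma \ref{lem:join}.

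Now suppose that $S$ has infinitely many ends, hence one or two limit ends.
A connected orientable surface is determined by its genus, its space of ends, and the subset of nonplanar ends \cite{Ric}.
So $S$ is determined by its genus, the number of its limit ends, and which of those are nonplanar.
We apply Lemma \ref{lem:join} to a sequence indexed by $\mathbb N$ or by $\Z$, according to the number of limit ends.
If $S$ has finite genus $g$, we use $\mathsf S_g$ once and $\mathsf S_0$ everywhere else.
Otherwise we use $\mathsf S_1$ in each direction that corresponds to a nonplanar end, and $\mathsf S_0$ in the other direction, if there is one.
Only two different stacks appear, so they are $N$-balanced for a common $N$.
\end{proof}

\section{Applications}

We begin with genus zero, where the contrast with minimal surfaces is sharpest.
Here the ends can be prescribed, provided that they are close together and their gaps are comparable.

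\begin{theorem}[Planar domains with prescribed ends]\label{thm:planar}
For every $N\ge1$ there is $\eta_0>0$ with the following property.
Let $I\subset\Z$ be an interval with at least three elements, let $0<\eta<\eta_0$, and let $(h_\ell)_{\ell\in I}$ satisfy
\[
\eta\le h_{\ell+1}-h_\ell\le N\eta .
\]
Then there is a connected, properly embedded translator of genus zero whose isolated ends are paraboloidal, with exactly the heights $h_\ell$.
\end{theorem}

\begin{proof}
Choose $\tau$ small with $2\tau\log(1/\tau)=\eta$, and take one neck of weight $c_\ell=(h_{\ell+1}-h_\ell)/\eta$ on each level.
Then apply Lemma \ref{lem:chain} and Proposition \ref{prop:glue}.
\end{proof}

Finite $I$ gives counterexamples to the analogue of the L\'opez--Ros theorem, with any number $k\ge3$ of ends.
The choice $I=\mathbb N$ gives planar domains with exactly one limit end, which do not exist among minimal surfaces \cite{MPR1}.
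The choice $I=\Z$ gives planar domains with two limit ends and infinitely many free parameters, whereas Riemann's examples form a single curve up to similarity \cite{MPR2}.

The periodic stack gives the closest analogue of Riemann's examples.

\begin{corollary}[A translating Riemann example]\label{cor:riemann}
For every sufficiently small $\eta>0$ there is a connected, properly embedded translator of genus zero which is invariant under $(x,z)\mapsto(-x,z+\eta)$, and whose isolated ends are paraboloidal, of heights $\ell\eta$ for $\ell\in\Z$.
\end{corollary}

This surface is a tower of bowls desingularized inside a thin cylinder, as asked for in \cite[Remark 1.2]{CO}.
It also shows that Halldorsson's helicoidal surfaces \cite{Hal} are not the only nonplanar translators that are periodic in their direction of motion, which is the question motivating \cite{CO}.

The examples of finite topology have finite entropy, and neither their entropy nor their ends determine their genus.

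\begin{corollary}[Entropy and nonuniqueness]\leavevmode
\begin{enumerate}[\upshape(i)]
\item For all $g\ge0$ and $k\ge3$, there is a properly embedded translator of genus $g$, with $k$ paraboloidal ends and entropy $k\sqrt{2\pi/e}$.
\item For every $g_0$, there are three heights such that, for each $g=0,\dots,g_0$, some connected properly embedded translator of genus $g$ has exactly three ends, which are paraboloidal with these heights.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let $M$ be given by Theorem \ref{thm:main}.
Its ends are exponentially close to bowls.
So $M$ has bounded area ratios, and $(M+t\ee_3)/\sqrt t$ converges as $t\to\infty$ to the cylinder $\{|x|=\sqrt2\}$ with multiplicity $k$.
By Huisken's monotonicity formula \cite{Hui}, the entropy of $M$ is the Gaussian area of this limit, which is $k\sqrt{2\pi/e}$.

For (ii), use the weights $1$ and $g_0+1$ in Lemmas \ref{lem:chain} and \ref{lem:polygon}, and apply Proposition \ref{prop:glue} with the same $\tau$ for all $g\le g_0$.
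\end{proof}

\begin{remark}[Two ends]\label{rem:two}
For a stack with two sheets and $n$ necks of weight $c$, formula \eqref{eq:force} gives
\[
\sum_j\xi_j\cdot F_j(\xi)=\frac c{32}\sum_j|\xi_j|^4+c\,n(n-1).
\]
The only zero of $F$ is therefore a single neck at the apex, which corresponds to the translating catenoids with small waist.
Our method thus produces no example with two paraboloidal ends and positive genus.
Whether such examples exist, and whether the translating catenoids satisfy an analogue of Schoen's uniqueness theorem \cite{Sch}, is not decided here.
\end{remark}

\end{document}
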